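\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Stab}{Stab}
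\DeclareMathOperator{\Pc}{Pc}
\DeclareMathOperator*{\mean}{mean}

\title[Growth, divergence and von Neumann equivalence]{Detecting growth and divergence in the von Neumann algebras of free-by-cyclic groups and Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the group von Neumann algebra of a free-by-cyclic group determines whether its monodromy grows exponentially or polynomially and, in the second case, determines the degree. The measure equivalence class of the group does the same. We prove the corresponding statements for the hypergraph index of a non-amenable Coxeter group, and hence for the degree of polynomial divergence of a non-amenable right-angled Coxeter group. All of these results hold for the coarser relation of von Neumann equivalence.
\end{abstract}
\maketitle

\section{Introduction}

An automorphism $\varphi$ of a finitely generated free group $F$ defines the \emph{free-by-cyclic group}
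\[ F\rtimes_\varphi\Z=\langle F,t \mid twt^{-1}=\varphi(w)\text{ for all }w\in F\rangle \]
with \emph{monodromy} $\varphi$. Under iteration of $\varphi$, the length of a conjugacy class of $F$ grows either polynomially or exponentially. We set $\deg\varphi=\infty$ if some conjugacy class grows exponentially, and otherwise we let $\deg\varphi$ be the largest degree that occurs.

This number is a quasi-isometry invariant of the group, because it governs the rate at which geodesics diverge \cite{Macura,Hagen,Mutanguha}. We address the problem of whether it is also an invariant of measure equivalence, or of the group von Neumann algebra. Neither of these retains the word metric. We show that the answer to both questions is yes, and we obtain a parallel result for Coxeter groups.

Two countable groups $G$ and $H$ are \emph{measure equivalent} if they have commuting measure-preserving actions on a measure space, each with a fundamental domain of finite positive measure. They are \emph{W$^*$-equivalent} if their von Neumann algebras $L(G)$ and $L(H)$ are isomorphic. Ishan--Peterson--Ruth \cite{IPR} define \emph{von Neumann equivalence} by allowing the measure space to be non-commutative. It is implied by measure equivalence, by W$^*$-equivalence, and by stable isomorphism of group factors.

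\begin{introtheorem}\label{thm:A}
Let $F$ and $F'$ be free groups of finite rank at least two. If $F\rtimes_\varphi\Z$ and $F'\rtimes_\psi\Z$ are von Neumann equivalent, then $\deg\varphi=\deg\psi$. In particular, this holds if they are measure equivalent or W$^*$-equivalent.
\end{introtheorem}

For example, for $d\ge1$ the automorphism $a_0\mapsto a_0$, $a_i\mapsto a_ia_{i-1}$ of the free group on $a_0,\dots,a_d$ has degree $d$. The resulting free-by-cyclic groups are pairwise not measure equivalent, and their II$_1$ factors are pairwise not stably isomorphic. All $\ell^2$-Betti numbers of these groups vanish, so those invariants cannot tell them apart.

For a Coxeter system, the role of the degree is played by the \emph{hypergraph index}. This is a non-negative integer or $\infty$, and it is computed from the Coxeter presentation. It was defined by Levcovitz \cite{Lev19} in the right-angled case and by Dani--Naqvi--Soroko--Thomas \cite{DNST} in general.

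\begin{introtheorem}\label{thm:B}
Let $(W,S)$ and $(W',S')$ be Coxeter systems of finite rank, with $W$ and $W'$ non-amenable. If $W$ and $W'$ are von Neumann equivalent, then the two systems have the same hypergraph index.
\end{introtheorem}

Amenable groups have to be excluded: $D_\infty$ and $D_\infty\times D_\infty$ are measure equivalent, and their indices are $\infty$ and $0$. In the right-angled case, Theorem~\ref{thm:B} has a geometric formulation.

\begin{introcorollary}\label{cor:C}
Let $W$ and $W'$ be non-amenable right-angled Coxeter groups which are von Neumann equivalent. If $W$ has polynomial divergence of degree $k+1$, or equivalently is strongly thick of order $k$, then the same is true of $W'$.
\end{introcorollary}
\begin{proof}
Levcovitz \cite[Theorem A and Corollary B]{Lev20} shows that a right-angled Coxeter group has either of these properties exactly when its hypergraph index is $k$. Now apply Theorem~\ref{thm:B}.
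\end{proof}

Every degree occurs in Corollary~\ref{cor:C}, by the examples of Dani--Thomas \cite{DT}.

We turn to earlier work. Macura \cite{Macura} proved that the degree is a quasi-isometry invariant among polynomially growing monodromies. Exponential growth is detected by relative hyperbolicity \cite{GauL,Ghosh,DL,Hagen}. Mutanguha \cite{Mutanguha} characterizes the growth in terms of splittings, and a finer invariant of exponentially growing monodromies is studied in \cite{DGGMU}. Measure equivalence rigidity of free-by-cyclic groups is one of the topics of the problem list \cite[Section 3]{AIM}. To our knowledge, no analogue of Macura's theorem was known for measure equivalence or for W$^*$-equivalence. Theorem~\ref{thm:A} supplies both. It does not attempt to separate groups of the same degree.

For graph products with infinite vertex groups there are strong classification theorems, up to measure equivalence \cite{HH,EH}, W$^*$-equivalence \cite{HI} and von Neumann equivalence \cite{DV}. Less is known about the von Neumann algebras of Coxeter groups. Borst--Caspers \cite{BC} determine which right-angled Coxeter groups give strongly solid algebras, and Dumas--Huang--Kunnawalkam Elayavalli--Teryoshin \cite{DHKT} study when the number of free components can be recovered. Theorem~\ref{thm:B} places no condition on the Coxeter diagram apart from non-amenability.

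Both theorems are proved by the same method. Given a family of infinite subgroups, group its members into \emph{clusters} by joining those with infinite intersection, and pass to the stabilizers of the clusters. Merging procedures of this kind underlie thickness \cite{BDM} and the hypergraph index \cite{Lev19,Lev20}. We show that a von Neumann equivalence respects every round of the procedure, and hence the number of rounds needed to reach the whole group.

In Section~\ref{sec:clusters} we say what it means for a subgroup of $G$ to be \emph{carried} by a family of subgroups of $H$, and we prove that this property survives one round of merging. To start the induction we need subgroups which are carried automatically. These come from Section~\ref{sec:commuting}, where we locate cyclic subgroups with non-amenable centralizer, using either percolation on a set of walls or bi-exactness. The amenable pieces of a group cannot be located in this way, although they can affect the number of rounds. We recover them at the round in which they are needed, as normalizers of subgroups that have already been located. Sections~\ref{sec:fbc} and~\ref{sec:cox} carry out the induction for the two classes of groups, and Section~\ref{sec:main} completes the proofs.

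\section{Preliminaries}\label{sec:prelim}
\emph{We fix notation for couplings and state the results on free-by-cyclic groups and Coxeter groups that we use. All groups are countable.}

\subsection{Couplings}
Let $\cM\neq0$ be a von Neumann algebra with a faithful normal semifinite trace $\Tr$. For positive $x,y$ we write $\Tr(xy)$ for $\|x^{1/2}y^{1/2}\|_2^2\in[0,\infty]$. A \emph{cutoff} for an action of a group $H$ on $\cM$ is a positive element $c$ with $\sum_{h\in H}h(c)=1$. We abbreviate $h(c)$ to $c_h$. Summing the $c_h$ over a right transversal gives a cutoff for any subgroup of $H$.

\begin{definition}[Coupling]
A \emph{coupling from $G$ to $H$} is a trace-preserving action of $G\times H$ on some $(\cM,\Tr)$ such that $G$ has a cutoff and $H$ has a cutoff of finite trace. It is \emph{two-sided} if $G$ also has a cutoff of finite trace.
\end{definition}

By definition, $G$ and $H$ are von Neumann equivalent if they have a two-sided coupling in which both cutoffs can be taken to be projections \cite[Definition 1.1]{IPR}. We allow general cutoffs in order to be able to pass to corners. In a coupling, $c$ always denotes a cutoff for $H$, and the trace is scaled so that $\Tr(c)=1$.

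\begin{lemma}\label{lem:trace}
Let $b$ and $b'$ be cutoffs for a trace-preserving action of $L$. Suppose that each $l\in L$ multiplies $x\in\cM$ by a central unitary. Then $\Tr(b\,x^*x)=\Tr(b'\,xx^*)$.
\end{lemma}
\begin{proof}
We have $\Tr(b\,x^*x)=\sum_l\|l(b')^{1/2}xb^{1/2}\|_2^2=\sum_l\|b'^{1/2}x\,l^{-1}(b)^{1/2}\|_2^2=\Tr(b'\,xx^*)$.
\end{proof}

Thus $\Tr_L(x)=\Tr(bx)$ is a faithful normal trace on the fixed point algebra $\cM^L$, and it does not depend on $b$. It is therefore invariant under trace-preserving automorphisms that commute with $L$. In a coupling, for $L\le H$ and positive $x\in\cM^L$, we have
\begin{equation}\label{eq:trace}
\Tr_L(x)=\sum_{hL\in H/L}\Tr(c\,h(x)).
\end{equation}

\subsection{Bi-exactness}
Let $\cG$ be a non-empty, conjugation-invariant family of subgroups of $H$. Let $c_0(\cG)$ be the closed ideal of $\ell^\infty(H)$ generated by the indicator functions of the cosets $Lt$, where $L\in\cG$ and $t\in H$. Write $\phi^t(y)=\phi(yt)$, and set
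\[ C_\cG=\{\phi\in\ell^\infty(H) : \phi-\phi^t\in c_0(\cG)\text{ for all }t\in H\}\,/\,c_0(\cG). \]
The group $H$ is \emph{bi-exact relative to $\cG$} if its left translation action on the spectrum of $C_\cG$ is topologically amenable \cite[Section 15.2]{BO}. Explicitly, there is a net of finitely supported families $(\mu^j_h)_{h\in H}$ of positive elements of $C_\cG$ such that
\begin{equation}\label{eq:amenable}
\sum_h\mu^j_h=1\qquad\text{and}\qquad\lim_j\Big\|\sum_h|t(\mu^j_h)-\mu^j_{th}|\Big\|=0\quad\text{for all }t\in H.
\end{equation}

\begin{theorem}[Oyakawa \cite{Oyakawa}; see also {\cite[Theorem 3.14]{CTY}}]\label{thm:biexact}
A finitely generated group which is hyperbolic relative to finitely many exact subgroups is bi-exact relative to the conjugates of these subgroups.
\end{theorem}

\subsection{Free-by-cyclic groups}
Let $H=F\rtimes_\varphi\Z$, where $F$ now has any finite rank, and write $\deg H=\deg\varphi$. The \emph{height} of an element is its image in $\Z$. A \emph{torus} is a subgroup $P\not\le F$ whose \emph{fibre} $P\cap F$ is finitely generated. A torus is again free-by-cyclic, with monodromy given by an element of least positive height. It is amenable exactly when its fibre is cyclic or trivial, and then it is virtually abelian of degree $0$. We use the following results.

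\begin{enumerate}
\item[(F1)] For $\alpha\in\operatorname{Aut}(F)$ and $w\ne1$, the length $|\alpha^n(w)|$ grows like $\lambda^nn^m$ with $\lambda\ge1$ and $m\ge0$ an integer. The elements of polynomial growth form a finitely generated subgroup, and their degrees are bounded. If $\deg\varphi=0$, then a power of $\varphi$ is inner. See \cite[Theorem 3, Proposition 1.4, Lemmas 1.7 and 2.3]{Levitt}.
\item[(F2)] If $1\le\deg H<\infty$, then a finite-index subgroup $F\rtimes_{\varphi^m}\Z$ acts on a tree so that the vertex stabilizers are tori of smaller degree. The edge stabilizers are isomorphic to $\Z^2$ if $\deg H=1$, and to $\Z$ otherwise. See \cite[Proposition 5.2.2]{AM} and \cite[Proposition 2.5]{AHK}, where the vertex groups are constructed as mapping tori; the second splitting goes back to \cite{Macura}.
\item[(F3)] If $\deg H=\infty$, then $H$ is hyperbolic relative to a finite, possibly empty, collection of tori of finite degree \cite{GauL,Ghosh,DL}.
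\item[(F4)] Let $F_0,F_1\le F$ be finitely generated and non-trivial. Then $F_0\cap F_1$ is finitely generated. Only finitely many double cosets $F_0wF_1$ satisfy $F_0\cap wF_1w^{-1}\neq1$. The number of conjugates of $F_0$ containing a given non-trivial element is uniformly bounded, and $F_0$ has finite index in its commensurator in $F$. See \cite{Stallings,GMRS}.
\end{enumerate}

\subsection{Coxeter groups}
Let $(W,S)$ be a Coxeter system of finite rank. A set $T\subset S$ is \emph{spherical} if $W_T=\langle T\rangle$ is finite. It is \emph{essential} if it is non-empty and none of its irreducible components is spherical. We write $T^\perp$ for the set of elements of $S\setminus T$ that commute with all of $T$. A \emph{parabolic} subgroup is a conjugate of some $W_T$. The following facts can be found in \cite{Davis,Deodhar,Krammer}.

\begin{enumerate}
\item[(C1)] Intersections of parabolic subgroups are parabolic. A parabolic subgroup contained in $W_E$ is conjugate in $W_E$ to some $W_T$ with $T\subset E$. Hence chains of parabolic subgroups have bounded length, and every subset $Y\subset W$ lies in a smallest parabolic subgroup $\Pc(Y)$. If $\langle Y\rangle$ is finite, then so is $\Pc(Y)$.
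\item[(C2)] Let $T$ be essential. If $wW_Tw^{-1}=W_{T'}$, then $T=T'$ and $w\in W_{T\cup T^\perp}$. No proper parabolic subgroup of $W_T$ has finite index.
\item[(C3)] The group $W$ is linear over $\mathbb R$. It is amenable exactly when every irreducible component of $S$ is spherical or affine. Proper subsets of an irreducible affine set are spherical.
\item[(C4)] If $W$ is irreducible and non-amenable and $\Pc(g)=W$, then $\langle g\rangle$ has finite index in the centralizer of $g$ \cite[Corollary 6.3.10]{Krammer}.
\end{enumerate}

By (C1) and (C2), an infinite parabolic subgroup $L$ has a unique finite-index parabolic subgroup $L^\circ$ which is conjugate to some $W_T$ with $T$ essential. The commensurator $\Comm(L)$ is the normalizer of $L^\circ$, so it is conjugate to $W_{T\cup T^\perp}$.

\subsection{Hypergraph index}
We follow \cite{DNST}. Consider the subsets $T_1\sqcup T_2$ of $S$ in which $T_1$ commutes with $T_2$, and in which either both $T_i$ are non-spherical, or $T_1$ is irreducible affine of rank at least $3$ and $T_2$ is spherical. The maximal subsets of this kind are called \emph{wide}. A \emph{slab} is a set $T\cup T^\perp$ which lies in no wide set, where $T$ is minimal non-spherical and $T^\perp\ne\emptyset$. In a slab, $T^\perp$ is necessarily spherical.

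Let $\Lambda_0(S)$ consist of the wide sets and the slabs. On $\Lambda_k(S)$, take the equivalence relation generated by having non-spherical intersection. For $E\in\Lambda_k(S)$, let $E^+$ be the union of the members of its class, and let $\Lambda_{k+1}(S)$ consist of the sets $E^+$. The \emph{hypergraph index} is the least $k$ with $S\in\Lambda_k(S)$. It is $\infty$ if there is no such $k$ or if there is no wide set. For right-angled systems this agrees with the index of \cite{Lev19}.

\section{Clusters in couplings}\label{sec:clusters}
\emph{We attach a projection to each pair of subgroups $K\le G$ and $L\le H$. Lemma~\ref{lem:normalizer} describes how these projections behave under normalizers, and Proposition~\ref{prop:cluster} describes how they behave under merging.}

\subsection{Supports}
Fix a coupling $\cM$ from $G$ to $H$.

\begin{definition}[Carried subgroup]
For $K\le G$ and $L\le H$, let $\cB(K,L)$ be the set of positive $x\in\cM^{K\times L}$ such that $\sum_{hL\in H/L}h(x)$ is bounded. Let $z(K,L)$ be the supremum of the support projections of the elements of $\cB(K,L)$. We say that $K$ is \emph{carried} by a family $\cP$ of subgroups of $H$ if $\bigvee_{L\in\cP}z(K,L)=1$.
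\end{definition}

This is a version for couplings of Popa's intertwining-by-bimodules \cite{Popa06} and of Sako's measured embeddings of subgroups \cite{Sako}. The three lemmas of this subsection have familiar counterparts in those settings; see also \cite{DHI}. The set $\cB(K,L)$ is closed under sums, and it contains the spectral projections $1_{[\epsilon,\infty)}(x)$, $\epsilon>0$, of its elements. Hence $z(K,L)$ is a strong limit of projections in $\cB(K,L)$.

\begin{lemma}\label{lem:support}
The projections $z(K,L)$ have the following properties.
\begin{enumerate}
\item An element $(g,h)$ sends $z(K,L)$ to $z(gKg^{-1},hLh^{-1})$.
\item The projection $z(K,L)$ is decreasing in $K$ and increasing in $L$. It does not change if $K$ or $L$ is replaced by a finite-index subgroup.
\item We have $z(K,L)\,z(K,L')=z(K,L\cap L')$.
\item If $K$ is infinite and $L$ is finite, then $z(K,L)=0$.
\item If the coupling is two-sided and $z(G,L)\ne0$, then $L$ has finite index in $H$.
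\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) and monotonicity in $K$ are clear. Let $x\in\cB(K,L)$. If $L\le L'$, then $\sum_{hL\in L'/L}h(x)$ lies in $\cB(K,L')$ and dominates $x$. If $L'$ has finite index in $L$, then $x\in\cB(K,L')$. If $K$ has finite index in $K'$, then $\sum_{gK\in K'/K}g(x)\in\cB(K',L)$. This proves (2).

For (3), denote the three projections by $z$, $z'$ and $z''$. Take a projection $e\in\cB(K,L)$ and an element $x\in\cB(K,L')$. The sum of the translates of $exe$ over $L/(L\cap L')$ is at most a multiple of $e$. Hence $exe\in\cB(K,L\cap L')$, and so $(1-z'')ex^{1/2}=0$. It follows that $(1-z'')ez'=0$, and then that $(1-z'')zz'=0$. Since $z''\le z$ and $z''\le z'$, we get $zz'=z''$.

For (4), let $x\in\cB(K,L)$. Then $\Tr(x)=\Tr(c\sum_{h\in H}h(x))$ is finite. If $b$ is a cutoff for $K$, then $\Tr(x)=\sum_{g\in K}\Tr(x\,g(b))$ is an infinite sum of equal terms. Thus $x=0$.

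For (5), the trace $\Tr_G$ on $\cM^G$ is finite, faithful and $H$-invariant. Applying it to $\sum_{hL}h(x)$, where $0\ne x\in\cB(G,L)$, gives $[H:L]\Tr_G(x)<\infty$.
\end{proof}

We use part (2) without further comment. For instance, subgroups and finite-index overgroups of a carried subgroup are carried.

\begin{lemma}\label{lem:corner}
Let $e\in\cB(K,L)$ be a non-zero projection. Then $e\cM e$ is a coupling from $K$ to $L$. For $K'\le K$ and $L'\le L$, the projection attached to $(K',L')$ in $e\cM e$ is at most $z(K',L')$.
\end{lemma}
\begin{proof}
Compressing cutoffs for $K$ and $L$ by $e$ gives cutoffs in $e\cM e$. The second has trace $\Tr_L(e)$, which is finite by \eqref{eq:trace}. If $\sum_{hL'\in L/L'}h(x)\le Ce$, then $\sum_{hL'\in H/L'}h(x)\le C\sum_{hL\in H/L}h(e)$, and this is bounded.
\end{proof}

\begin{lemma}\label{lem:normalizer}
Let $\cI$ be a family of subgroups of $H$ which is closed under conjugation and finite intersections. Suppose that it contains no infinite descending chain in which every inclusion has infinite index. Then for every infinite $A\le G$ and every $L\in\cI$,
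\[ z(A,L)\le\bigvee\big\{z\big(N_G(A),\Comm_H(L')\big) : L'\in\cI\text{ infinite}\big\}. \]
\end{lemma}
\begin{proof}
For $L\in\cI$ put
\[ y(L)=z(A,L)-\bigvee\{z(A,L') : L'\in\cI,\ L'\le L,\ [L:L']=\infty\}. \]
This projection is $N_G(A)$-invariant, and it vanishes if $L$ is finite. By induction using the chain condition, $z(A,L)\le\bigvee_{L'\in\cI}y(L')$.

Suppose that $L_1,L_2\in\cI$ are commensurable. If $L'$ has infinite index in $L_1$, then $L'\cap L_2$ has finite index in $L'$ and infinite index in $L_2$. By symmetry, $y(L_1)=y(L_2)$. Suppose instead that they are not commensurable, say $[L_1:L_1\cap L_2]=\infty$. Lemma~\ref{lem:support}(3) gives
\[ y(L_1)y(L_2)=y(L_1)\,z(A,L_1\cap L_2)\,y(L_2)=0. \]
Thus $y(L)$ is fixed by $\Comm_H(L)$, and its translates over $H/\Comm_H(L)$ are orthogonal. So $y(L)$ belongs to $\cB(N_G(A),\Comm_H(L))$.
\end{proof}

\subsection{Merging}
\begin{definition}[Cluster]
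Let $\cP$ be a conjugation-invariant family of subgroups of a group. Form the graph whose vertices are the infinite members of $\cP$, two of them being adjacent if their intersection is infinite. A \emph{cluster} of $\cP$ is a connected component of this graph. The group permutes the clusters by conjugation, and $\cP^+$ denotes the family of their stabilizers.
\end{definition}

Each member of a cluster normalizes itself, so it lies in the stabilizer of that cluster.

\begin{proposition}\label{prop:cluster}
Let $\cP$ be a conjugation-invariant family of subgroups of $H$, and let $\mathcal K$ be the family of all infinite subgroups of $G$ that are carried by $\cP$. Then every member of $\mathcal K^+$ is carried by $\cP^+$.
\end{proposition}
\begin{proof}
For $K\in\mathcal K$ and a cluster $\cC$ of $\cP$, put $z(K,\cC)=\bigvee_{L\in\cC}z(K,L)$. By Lemma~\ref{lem:support}(3) and (4), these projections are pairwise orthogonal as $\cC$ varies, and their sum is $1$. If $K'\le K$ is infinite, then $z(K',\cC)\ge z(K,\cC)$ for every $\cC$. Both families are partitions of unity, so equality holds.

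It follows that $z(K,\cC)$ depends only on $\cC$ and on the cluster $\mathcal D$ of $\mathcal K$ containing $K$. It is therefore invariant under $\Stab(\mathcal D)\times\Stab(\cC)$. Its translates over $H/\Stab(\cC)$ are orthogonal, so it lies in $\cB(\Stab(\mathcal D),\Stab(\cC))$. Summing over $\cC$ shows that $\Stab(\mathcal D)$ is carried by $\cP^+$.
\end{proof}

\section{Subgroups with non-amenable centralizer}\label{sec:commuting}
\emph{We give two criteria for a cyclic subgroup with non-amenable centralizer to be carried by a prescribed family. The first uses walls and the second uses bi-exactness.}

\medskip
Throughout this section, $\cM$ is a coupling from $G$ to $H$, $A\le G$ is infinite cyclic, and $B\le G$ is a non-amenable subgroup that commutes with $A$. Fix an invariant mean on $A$. Taking means in the weak$^*$ topology, define
\[ \Phi\colon\ell^\infty(H)\to\cM^A,\qquad\Phi(\phi)=\mean_{a\in A}\ \sum_{y\in H}\phi(y)\,a(c_y). \]
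This map is unital, positive and $H$-equivariant.

\subsection{Percolation on walls}
A \emph{wall structure} on $H$ consists of a countable $H$-set $\Omega$ and finite subsets $\Omega_h$, for $h\in H$, with $\Omega_{hy}=\Omega_h\mathbin{\triangle}h\Omega_y$. Then $h*\xi=\Omega_h\mathbin{\triangle}h\xi$ is an action by homeomorphisms on the compact space $2^\Omega$. Let $X$ be the closure of the orbit $\{\Omega_y : y\in H\}$.

\begin{definition}[Regular point]
A finite set $\sigma\subset\Omega$ is \emph{rigid} if $H_\sigma=\{h : h\sigma=\sigma\}$ is amenable. For $0<p<1$, a \emph{$p$-sample} of $\xi\subset\Omega$ is obtained by keeping each element independently with probability $p$. Let $\rho_p(\xi)$ be the probability that a $p$-sample of $\xi$ contains a rigid set. We call $\xi$ \emph{regular} if $\rho_p(\xi)=1$ for all $p$, and \emph{singular} otherwise.
\end{definition}

A finite set that contains a rigid set is rigid. By exhausting $\Omega$ with finite sets, we see that $\rho_p$ is an increasing limit of continuous functions. It is also monotone in $p$, so the set of regular points is Borel. Regularity is unaffected by changing finitely many elements of $\xi$, since a sample misses any given finite set with positive probability. Hence the set of regular points is invariant under the action $*$.

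\begin{proposition}\label{prop:walls}
Let $\theta$ be an equivariant Borel map from the set of singular points of $X$ to a countable $H$-set. Then $A$ is carried by the stabilizers of the points in the image of $\theta$.
\end{proposition}

The proof applies Popa's spectral gap argument \cite{Popa08} to a deformation built from the walls. The deformation is a Bernoulli variant of the Gaussian one in \cite{PS}.

\begin{proof}
The main step is the following estimate.

\begin{claim}\label{claim:gap}
As $p\to0$, the number $\alpha=\sum_y\Tr(c\,a(c_y))\,\rho_p(\Omega_y)$ tends to $0$ uniformly in $a\in A$.
\end{claim}
\begin{proof}
Consider the unitary representation of $G$ on
\[ \mathcal E=\bigoplus_\sigma L^2(\cM^{H_\sigma},\Tr_{H_\sigma}), \]
where $\sigma$ runs over representatives of the orbits of rigid sets. A cutoff for $B$ gives a $B$-equivariant unital positive map $\ell^\infty(B)\to\cM$. Averaging over the amenable groups $H_\sigma$ turns it into such a map with values in $\prod_\sigma\cM^{H_\sigma}$, which acts on $\mathcal E$ by left multiplication. Almost $B$-invariant unit vectors in $\mathcal E$ would therefore give an invariant mean on $B$. So there are a finite set $B_0\subset B$ containing $1$ and a constant $C$ such that
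\begin{equation}\label{eq:gap}
\|v\|\le C\max_{g\in B_0}\|gv-v\|\qquad\text{for all }v\in\mathcal E.
\end{equation}
Neither $B_0$ nor $C$ depends on $p$ or $a$.

Give $Z=\{\pm1\}^\Omega$ the product probability measure in which each coordinate $\epsilon_w$ has mean $\sqrt{1-p}$. Write $\epsilon_w=\sqrt{1-p}+\sqrt p\,\chi_w$. The products $\chi_\sigma=\prod_{w\in\sigma}\chi_w$, for $\sigma$ finite, form an orthonormal basis of $L^2(Z)$ which is permuted by $H$. Put
\[ \omega_y=\prod_{w\in\Omega_y}\epsilon_w=\sum_\sigma k_{y,\sigma}\chi_\sigma. \]
Then $k_{y,\sigma}^2$ is the probability that a $p$-sample of $\Omega_y$ equals $\sigma$. Moreover $h(\omega_y)=\omega_h\omega_{hy}$.

Let $\cN=\cM\mathbin{\bar\otimes}L^\infty(Z)$, with the product trace. The group $H$ acts diagonally and $G$ acts on the first factor. Write $\|x\|_c=\Tr(c\,x^*x)^{1/2}$, so that $\|x'x\|_c\le\|x'\|\,\|x\|_c$. If $H$ multiplies $x$ by central unitaries, then Lemma~\ref{lem:trace} gives
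\begin{equation}\label{eq:twist}
\|x\|_c=\|x^*\|_c=\|g(x)\|_c\qquad\text{for all }g\in G.
\end{equation}
Define self-adjoint contractions $U=\sum_yc_y\otimes\omega_y$ and $U_g=g(U)$. They satisfy $h(U_g)=\omega_hU_g$. By dominated convergence,
\[ \Tr(c(1-U_g))=\sum_y\Tr(c\,g(c_y))\big(1-(1-p)^{|\Omega_y|/2}\big)\longrightarrow0\quad\text{as }p\to0. \]
Fix $\delta>0$, and let $p$ be so small that this quantity is at most $\delta^2/2$ for all $g\in B_0$. Let $R=(1-U^2)^{1/2}$, which is $H$-invariant. Since $(1-u)^2$ and $1-u^2$ are at most $2(1-u)$ on $[-1,1]$, we have $\|R\|_c\le\delta$, and $\|U_g-U\|_c\le2\delta$ for $g\in B_0$.

Now fix $a\in A$ and put $V=U_aU\in\cN^H$. As $a$ commutes with $g\in B_0$,
\[ g(V)-V=U_{ga}(U_g-U)+a(U_g-U)\,U,\qquad 1-V^*V=R^2+U\,a(R)^2\,U. \]
Together with \eqref{eq:twist}, these identities give
\begin{equation}\label{eq:V}
\|g(V)-V\|_c\le4\delta\qquad\text{and}\qquad\|V\|_c^2\ge1-2\delta^2.
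\end{equation}

For $Y\in\cN^H$, let $Y_\sigma\in\cM$ be the coefficient of $\chi_\sigma$. Then $h(Y_\sigma)=Y_{h\sigma}$ and $\|Y\|_c^2=\sum_\sigma\|Y_\sigma\|_c^2$. The coefficients at the chosen rigid sets define a $G$-equivariant linear map $J\colon\cN^H\to\mathcal E$. By \eqref{eq:trace},
\[ \|JY\|^2=\sum_{\sigma\text{ rigid}}\|Y_\sigma\|_c^2\le\|Y\|_c^2. \]
Thus \eqref{eq:gap} and \eqref{eq:V} give $\|JV\|\le4C\delta$.

We compute $\|V\|_c^2$ in a second way. Since $h(U_aV)=\omega_hU_aV$,
\[ \|V\|_c^2=\Tr(c\,UU_aV)=\sum_h\Tr\big(c\,h(c\,U_aV)\big)=\Tr(c\,U_aV)=\sum_{y,\sigma}k_{y,\sigma}\Tr(c\,a(c_y)V_\sigma). \]
The absolute value of the last trace is at most $\Tr(c\,a(c_y))^{1/2}\,\|a(c_y)^{1/2}V_\sigma c^{1/2}\|_2$. The squares of the second factor sum over $y$ to $\|V_\sigma\|_c^2$. Apply the Cauchy--Schwarz inequality separately to the terms with $\sigma$ non-rigid and to those with $\sigma$ rigid. We obtain
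\[ 1-2\delta^2\le(1-\alpha)^{1/2}\|V\|_c+\alpha^{1/2}\|JV\|\le(1-\alpha)^{1/2}+4C\delta. \]
Since $\delta$ was arbitrary, the claim follows.
\end{proof}

Compose $\Phi$ with the map $C(X)\to\ell^\infty(H)$ induced by $y\mapsto\Omega_y$. The result is integration against a unique positive operator valued Borel measure $m$ on $X$. This measure is $H$-equivariant, takes values in $\cM^A$, and has $m(X)=1$. By Claim~\ref{claim:gap} and monotone convergence, the integral of $\rho_p$ against $\Tr(c\,m(\cdot))$ tends to $0$ with $p$. So the set $X_0$ of regular points satisfies $\Tr(c\,m(X_0))=0$. As $m(X_0)$ is $H$-invariant and $\Tr_H$ is faithful, $m(X_0)=0$.

The elements $m(\theta^{-1}(i))$ therefore sum to $1$. By equivariance, $m(\theta^{-1}(i))$ lies in $\cB(A,\Stab(i))$, and the proposition follows.
\end{proof}

\begin{corollary}\label{cor:tree}
If $H$ acts on a countable tree with amenable edge stabilizers, then $A$ is carried by the vertex stabilizers.
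\end{corollary}
\begin{proof}
Fix a vertex $o$. Let $\Omega$ be the set of edges, and let $\Omega_h$ be the set of edges of $[o,ho]$. Each point of $X$ is a segment or a ray issuing from $o$. A single edge is rigid, so rays are regular. Let $\theta$ send a singular segment $[o,v]$ to $v$.
\end{proof}

\subsection{Bi-exact groups}
The next proposition is needed only for exponentially growing monodromies. For von Neumann algebras it is due to Ozawa \cite{Ozawa}, \cite[Theorem 15.1.5]{BO}, and for measure equivalence to Sako \cite{Sako}. We need it for arbitrary couplings. Related arguments with equivariant positive maps appear in \cite{BoCa,IPR}.

\begin{proposition}\label{prop:biexact}
If $H$ is bi-exact relative to $\cG$, then $A$ is carried by $\cG$.
\end{proposition}
\begin{proof}
Suppose that $e=1-\bigvee_{L\in\cG}z(A,L)$ is non-zero. It is invariant under $AB\times H$. By Lemma~\ref{lem:corner} we may pass to $e\cM e$, and so assume that $z(A,L)=0$ for all $L\in\cG$. Since $\Phi(1_{Lt})\in\cB(A,L)$, the map $\Phi$ vanishes on $c_0(\cG)$. It therefore induces a map on $C_\cG$.

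\begin{claim}\label{claim:invariant}
We have $\Phi(C_\cG)\subset\cM^B$.
\end{claim}
\begin{proof}
Let $\phi$ represent an element of $C_\cG$, with $\|\phi\|_\infty\le1$. Let $g\in B$, and put $b=g(c)$. Then $\Phi(\phi)-g\Phi(\phi)$ is the mean of $a(D)$, where $D=\sum_y\phi(y)(c_y-b_y)$. For a finite set $T\subset H$, put $r=1-\sum_{t\in T}b_t$ and $r'=1-\sum_{t\in T}c_{t^{-1}}$. Then
\begin{equation}\label{eq:D}
D=\sum_{t\in T}\sum_y(\phi-\phi^t)(y)\,c_yb_{yt}+\sum_y\phi(y)\,y(cr)-\sum_y\phi(y)\,y(r'b),
\end{equation}
with weak$^*$ convergent sums.

Let $\psi=\Tr(x\,\cdot\,)$, where $0\le x\le\sum_{h\in Y}c_h$ for a finite set $Y\subset H$. Such functionals separate the points of $\cM$. Put $\psi_a=\psi\circ a$. On positive elements of $\cM^H$ we have $\psi_a\le|Y|\Tr_H$. We estimate the terms of \eqref{eq:D} with the inequality
\[ \Big|\psi_a\Big(\sum_yu_y^*v_y\Big)\Big|^2\le\psi_a\Big(\sum_yu_y^*u_y\Big)\,\psi_a\Big(\sum_yv_y^*v_y\Big). \]
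For the second term, factor $cr$ as $c^{1/2}\cdot c^{1/2}r$. The sum $\sum_yy(rcr)$ is bounded, because $rcr\le2c+2\sum_{t\in T}b_t$, and its value under $\Tr_H$ is $\Tr(rcr)$. So $\psi_a$ of the second term has modulus at most $|Y|\,\|c^{1/2}r\|_2$. In the same way, the third term contributes at most $|Y|\,\|r'b^{1/2}\|_2$. Both bounds are independent of $a$, and they tend to $0$ as $T$ exhausts $H$.

For fixed $t$, the squared modulus of $\psi_a$ on the inner sum of the first term is at most
\[ |Y|\,\psi_a\Big(\sum_y|\phi-\phi^t|^2(y)\,c_y\Big). \]
The mean of this over $a$ is $|Y|\,\psi(\Phi(|\phi-\phi^t|^2))=0$. Hence the mean of $\psi_a(D)$ is zero.
\end{proof}

We now construct an invariant mean on $B$, which is a contradiction. Let $\mathcal H$ be the Stinespring space of $\Phi$, obtained from the algebraic tensor product $C_\cG\otimes L^2(\cM)$ and the form
\[ \langle\phi\otimes\xi,\phi'\otimes\xi'\rangle=\langle\Phi(\overline{\phi'}\phi)\xi,\xi'\rangle. \]
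The algebra $C_\cG$ acts on the first factor, $\cM$ acts on the right of the second factor, and $H$ acts diagonally. By Claim~\ref{claim:invariant}, $B$ acts unitarily on the second factor, commuting with $C_\cG$ and $H$. Let $\mathcal L$ be the commutant of the right action of $\cM$. It contains the image of $C_\cG$, and $B\times H$ acts on it by conjugation.

The bounded maps $\xi\mapsto\phi\otimes\xi$ commute with $B$ and with the right action of $\cM$, and their ranges span a dense subspace. By polar decomposition and Zorn's lemma, there are partial isometries $v_i\colon L^2(\cM)\to\mathcal H$ which commute with these actions and satisfy $\sum_iv_iv_i^*=1$. If $d\in\cM$ is a cutoff for $B$, then $\sum_iv_idv_i^*$ is a cutoff for $B$ in $\mathcal L$. It gives the first of the following maps, all of which are unital, positive and $B$-equivariant:
\[ \ell^\infty(B)\longrightarrow\mathcal L\longrightarrow\mathcal L\cap C_\cG'\longrightarrow\mathcal L^H\longrightarrow\cM^H\longrightarrow\mathbb C. \]
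The second map averages over the abelian unitary group of $C_\cG$. The third is a pointwise weak$^*$ cluster point of the maps $x\mapsto\sum_h\mu^j_h\,h(x)$. Its values are $H$-invariant by \eqref{eq:amenable}, because the $\mu^j_h$ are central in $\mathcal L\cap C_\cG'$. The fourth is compression by the equivariant isometry $\xi\mapsto1\otimes\xi$, and the last is $\Tr_H$. The composition is an invariant mean on $B$.
\end{proof}

\section{Growth in free-by-cyclic groups}\label{sec:fbc}
\emph{We define families $\cP_k$ of tori of degree at most $k$ and show that merging raises $k$ by at most one. The goal is Proposition~\ref{prop:fbc}, which says that a non-amenable torus of degree $k$ is carried by $\cP_k$.}

\subsection{The families $\cP_k$}
Let $H=F\rtimes_\varphi\Z$. For $s\in H$ of positive height and $k\ge0$, put
\[ Q_k(s)=\{w\in F : |s^nws^{-n}|=O(n^k)\text{ as }n\to+\infty\},\qquad P_k(s)=Q_k(s)\rtimes\langle s\rangle. \]
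Automorphisms of $F$ are bi-Lipschitz. Hence $Q_k(s)$ is a subgroup normalized by $s$, we have $Q_k(s^m)=Q_k(s)$ for $m\ge1$, and the family $\cP_k=\cP_k(H)$ of all the $P_k(s)$ is invariant under conjugation.

\begin{remark}\label{rem:degree}
If $P_k(s)$ has finite index in $H$, then every element of $F$ has a positive power in $Q_k(s)$. Since $s$ acts on conjugacy classes as a positive power of $\varphi$, it follows that $\deg H\le k$.
\end{remark}

\begin{lemma}\label{lem:fg}
Each $P_k(s)$ is a torus.
\end{lemma}
\begin{proof}
By (F1), $Q_k(s)$ is finitely generated for large $k$. We use descending induction, so let $k\ge1$ and assume that $Q=Q_k(s)$ is finitely generated. Scale the Cayley tree of $F$ by $n^{-k}$, and let $w\in Q$ act on it as $s^nws^{-n}$. An ultralimit based at the identity is an action of $Q$ on an $\mathbb R$-tree. By (F1), the stabilizer of the base point is $Q_{k-1}(s)$.

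Suppose that two elements fix a non-degenerate arc. For suitable $n$, both translate a common segment of the Cayley tree by amounts that are small compared with its length. Their commutator then fixes a point of the Cayley tree, so it is trivial. Hence arc stabilizers are cyclic.

Let $T$ be a point fixed by $Q$ if there is one, and the minimal subtree otherwise. The stabilizer of a point outside $T$ fixes an arc. The stabilizer of a point of $T$ is $Q$ in the first case. In the second case it has finite rank, since Gaboriau--Levitt \cite[Section III]{GL} prove this for every minimal action of a finitely generated free group on an $\mathbb R$-tree with cyclic arc stabilizers. So $Q_{k-1}(s)$ is finitely generated.
\end{proof}

\begin{lemma}\label{lem:tori}
A non-trivial intersection of two tori is a torus. A torus with non-trivial fibre has finite index in its commensurator.
\end{lemma}
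\begin{proof}
Let $P$ and $P'$ be tori with fibres $F_0$ and $F_0'$. By (F4), it suffices to show that $P\cap P'\not\le F$ when $F_0\cap F_0'\ne1$. Choose $s\in P$ and $s'\in P'$ of the same positive height, and put $w_n=s^{-n}s'^n\in F$. Then
\[ F_0\cap w_nF_0'w_n^{-1}=s^{-n}(F_0\cap F_0')s^n\ne1. \]
By (F4), $w_n=uw_mu'$ for some $m\ne n$, $u\in F_0$ and $u'\in F_0'$. The element $s^mu^{-1}s^{-n}=s'^mu's'^{-n}$ lies in $P\cap P'$ and has non-zero height.

If $F_0\ne1$, then $F_0$ has finite index in $\Comm_H(P)\cap F$ by (F4). The image of $P$ has finite index in $\Z$, and the second statement follows.
\end{proof}

\begin{lemma}\label{lem:fbc-merge}
Every member of $\cP_k^+$ has a finite-index subgroup contained in a member of $\cP_{k+1}$.
\end{lemma}
\begin{proof}
For elements of positive height, write $s\approx s'$ if there are $m,m'\ge1$ such that $s^m$ and $s'^{m'}$ have the same height and $|s^{mn}s'^{-m'n}|=O(n^{k+1})$. This is an equivalence relation. If $s'=ws^m$ with $w\in Q_k(s)$ and $m\ge1$, then
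\[ s'^ns^{-mn}=w\,(s^mws^{-m})\cdots(s^{m(n-1)}ws^{-m(n-1)}), \]
so $s'\approx s$. If $P_k(s)\cap P_k(s')$ is infinite, then it contains an element of positive height, by Lemmas~\ref{lem:fg} and~\ref{lem:tori}. Consequently $s\approx s'$ whenever $P_k(s)$ and $P_k(s')$ lie in the same cluster.

Let $L$ be the stabilizer of the cluster of $P_k(s)$. For $w\in L\cap F$ we get $wsw^{-1}\approx s$. That is, $|ws^{mn}w^{-1}s^{-mn}|=O(n^{k+1})$ for some $m$, and so $w\in Q_{k+1}(s)$. The finite-index subgroup $(L\cap F)\langle s\rangle$ of $L$ therefore lies in $P_{k+1}(s)$.
\end{proof}

\subsection{Couplings to a free-by-cyclic group}
\begin{lemma}\label{lem:fbc-normalizer}
Consider a coupling from a group $G$ to $H$, and let $A\le G$ be infinite. If $A$ is carried by a conjugation-invariant family $\mathcal T$ of tori, then $N_G(A)$ is carried by $\mathcal T\cup\cP_0$. In particular, if $A$ is carried by $\cP_k$, then so is $N_G(A)$.
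\end{lemma}
\begin{proof}
Fix $P\in\mathcal T$, and let $\cI$ be the family of finite intersections of conjugates of $P$. Its non-trivial members are tori, by Lemma~\ref{lem:tori}. In an infinite descending chain in $\cI$ with infinite indices, the fibres would be non-trivial and strictly decreasing. Each of them is an intersection of fibres of conjugates of $P$. However, the fibres of conjugates of $P$ fall into finitely many $F$-conjugacy classes, so by (F4) only boundedly many of them can share a non-trivial element. Thus there is no such chain, and Lemma~\ref{lem:normalizer} applies to $\cI$.

It remains to examine the commensurator of an infinite $L\in\cI$. If $L$ has non-trivial fibre, then $L$ has finite index in $\Comm_H(L)$ and lies in a conjugate of $P$. Otherwise $L=\langle s\rangle$, with $s$ of positive height. By comparing heights, each element of $\Comm_H(L)$ commutes with a positive power of $s$. So $\Comm_H(L)\cap F\le Q_0(s)$, and a finite-index subgroup of $\Comm_H(L)$ lies in $P_0(s)$.
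\end{proof}

\begin{lemma}\label{lem:fbc-base}
Let $K=A\times B$, with $A$ infinite cyclic and $B$ non-amenable. In every coupling from $K$ to a free-by-cyclic group $H$, the group $K$ is carried by $\cP_0(H)$.
\end{lemma}
\begin{proof}
We use induction on $\deg H\in\{0,1,\dots,\infty\}$. If $\deg H=0$, then some element $s$ of positive height centralizes $F$. Then $P_0(s)$ has finite index and $z(K,P_0(s))=1$.

Suppose that $\deg H>0$. We claim that $A$ is carried by the tori of smaller degree. If $\deg H$ is finite, this follows from Corollary~\ref{cor:tree} applied to the finite-index subgroup in (F2), together with Lemma~\ref{lem:corner} for $e=1$. If $\deg H=\infty$, it follows from (F3), Theorem~\ref{thm:biexact} and Proposition~\ref{prop:biexact}. Here we use that free-by-cyclic groups are exact, and that the trivial subgroup may be added to the peripheral family without effect, by Lemma~\ref{lem:support}(4).

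By Lemma~\ref{lem:fbc-normalizer}, $K$ is carried by $\cP_0(H)$ together with the tori of smaller degree. Let $P$ be such a torus and let $e\in\cB(K,P)$ be a non-zero projection. By induction, $K$ is carried by $\cP_0(P)$ in the coupling $e\cM e$. Each member of $\cP_0(P)$ lies in a member of $\cP_0(H)$. So Lemma~\ref{lem:corner} gives $e\le\bigvee_{L\in\cP_0(H)}z(K,L)$. The same bound then holds for $z(K,P)$, which completes the induction.
\end{proof}

\begin{proposition}\label{prop:fbc}
Consider a coupling from $G$ to $H$, where both groups are free-by-cyclic. Every non-amenable torus $K\le G$ of finite degree $k$ is carried by $\cP_k(H)$.
\end{proposition}
\begin{proof}
If $k=0$, then $K$ is virtually the product of $\Z$ and a non-abelian free group, and Lemma~\ref{lem:fbc-base} applies. Let $k\ge1$, and assume the statement for smaller degrees. After passing to a finite-index subgroup, $K$ acts on a tree as in (F2).

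We first check that some vertex group is non-amenable. Otherwise each vertex group has degree $0$, so it is virtually contained in a member of $\cP_0(K)$. The edge groups are infinite. Hence the members of $\cP_0(K)$ that virtually contain a vertex group all lie in one cluster, and $K$ stabilizes this cluster. Lemma~\ref{lem:fbc-merge} and Remark~\ref{rem:degree}, applied to $K$, give $k=1$. The edge groups are then isomorphic to $\Z^2$, so they have finite index in the adjacent vertex groups. Thus $K$ commensurates a vertex group, whose fibre is non-trivial. By Lemma~\ref{lem:tori}, $K$ is amenable, a contradiction.

By induction, the non-amenable vertex groups are carried by $\cP_{k-1}(H)$. Let $P$ be an amenable vertex group which is adjacent to a vertex group $P'$ carried by $\cP_{k-1}(H)$. An abelian subgroup $P_1$ of finite index in $P$ normalizes the infinite subgroup $P_1\cap P'$ of $P'$. So $P$ is also carried by $\cP_{k-1}(H)$, by Lemma~\ref{lem:fbc-normalizer}. Since the tree is connected, this applies to every vertex group.

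The vertex groups therefore lie in a single cluster of subgroups carried by $\cP_{k-1}(H)$, and $K$ stabilizes this cluster. By Proposition~\ref{prop:cluster} and Lemma~\ref{lem:fbc-merge}, $K$ is carried by $\cP_k(H)$.
\end{proof}

\section{Hypergraphs of Coxeter groups}\label{sec:cox}
\emph{We run the same induction for Coxeter groups, with parabolic subgroups in place of tori. The result is Proposition~\ref{prop:cox}.}

\medskip
Fix a Coxeter system $(W,S)$ and a coupling from a group $G$ to $W$. In this section, $\cP_k$ denotes the family of parabolic subgroups that lie in a conjugate of $W_E$ for some $E\in\Lambda_k(S)$.

\begin{lemma}\label{lem:cox-merge}
Every member of $\cP_k^+$ is contained in a member of $\cP_{k+1}$.
\end{lemma}
\begin{proof}
Suppose that $gW_Eg^{-1}\cap g'W_{E'}g'^{-1}$ is infinite, where $E,E'\in\Lambda_k(S)$. We show that $E^+=E'^+$ and $gW_{E^+}=g'W_{E^+}$. Let $L$ be the intersection. By (C1),
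\[ L^\circ=(gu)W_T(gu)^{-1}=(g'u')W_{T'}(g'u')^{-1} \]
for some $u\in W_E$, $u'\in W_{E'}$ and essential sets $T\subset E$, $T'\subset E'$. By (C2), $T=T'$ and $(gu)^{-1}g'u'\in W_{T\cup T^\perp}$. In particular $E^+=E'^+$, and it remains to see that $T^\perp\subset E^+$.

We may assume that $T^\perp\ne\emptyset$. Choose a minimal non-spherical $T_0\subset T$. The set $T_0\cup T_0^\perp$ contains $T^\perp$, and it is a slab or lies in a wide set. So it lies in a member of $\Lambda_k(S)$. That member meets $E$ in a set containing $T_0$, so it is contained in $E^+$.

We can therefore assign the coset $gW_{E^+}$ to any infinite member of $\cP_k$ contained in $gW_Eg^{-1}$. This assignment is well defined, equivariant and constant on clusters. The stabilizer of the cluster thus lies in $gW_{E^+}g^{-1}$.
\end{proof}

\begin{lemma}\label{lem:cox-normalizer}
If an infinite subgroup $A\le G$ is carried by $\cP_k$, then so is $N_G(A)$.
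\end{lemma}
\begin{proof}
By (C1), Lemma~\ref{lem:normalizer} applies to $\cI=\cP_k$. Let $L\in\cP_k$ be infinite, with $L^\circ$ conjugate to $W_T$. If $T^\perp$ is spherical, then $L$ has finite index in $\Comm(L)$. Otherwise $T\cup T^\perp$ lies in a wide set, and $\Comm(L)\in\cP_0\subset\cP_k$.
\end{proof}

\begin{lemma}\label{lem:cox-base}
Let $A\le G$ be infinite cyclic with non-amenable centralizer. Then $A$ is carried by the conjugates of the groups $W_E$ with $E$ wide. In particular, $S$ has a wide subset.
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of reflections, on which $W$ acts by conjugation. Let $\Omega_h$ be the set of reflections whose walls separate the chambers $1$ and $h$. This is a wall structure, and $|\Omega_h|$ is the length of $h$.

If $\xi\in X$ is finite, put $\theta(\xi)=\xi$. Its stabilizer is finite, because $h*\xi=\xi$ implies $|\Omega_h|\le2|\xi|$. If $\xi$ is infinite, let $\theta(\xi)$ be the smallest parabolic subgroup $P$ that contains all but finitely many elements of $\xi$. It exists by (C1). Only finitely many reflections of $P$ lie outside $P^\circ$, so $P$ is conjugate to $W_T$ with $T$ essential. The stabilizer of $P$ is conjugate to $W_{T\cup T^\perp}$. The map $\theta$ is Borel and equivariant, and it takes countably many values. By Proposition~\ref{prop:walls} and Lemma~\ref{lem:support}(4), it suffices to show that an infinite $\xi$ is regular when $T\cup T^\perp$ lies in no wide set.

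In this case $T$ is irreducible and $T^\perp$ is spherical. For each of the countably many parabolic subgroups $Q\subsetneq P$, infinitely many elements of $\xi\cap P$ lie outside $Q$. So, almost surely, a $p$-sample of $\xi\cap P$ lies in none of these subgroups. By (C1), it then contains a finite set $\sigma$ with $\Pc(\sigma)=P$. We show that such a set $\sigma$ is rigid.

The stabilizer of $\sigma$ normalizes $P$, so it has a finite-index subgroup which lies in $P$ and centralizes $\sigma$. Suppose that this subgroup is non-amenable. By the Tits alternative it contains a free group with basis $g_1,g_2$. The normalizer of $\Pc(g_i)^\circ$ is parabolic and contains $\sigma$, so it contains $P$. As $P$ is irreducible, (C1) and (C2) give $\Pc(g_i)=P$. By (C4), each $\langle g_i\rangle$ meets $\langle\sigma\rangle$ in a finite-index subgroup of $\langle\sigma\rangle$. But $\langle\sigma\rangle$ is infinite by (C1), whereas $\langle g_1\rangle\cap\langle g_2\rangle=1$. This contradiction shows that $\sigma$ is rigid.
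\end{proof}

Now suppose that $G$ is itself a Coxeter group, with system $(G,S_G)$. We write $G_T$ for the subgroup generated by $T\subset S_G$. Lemma~\ref{lem:cox-base} gives no information about the following members of $\Lambda_0(S_G)$.

\begin{definition}[Dormant set]
A set $D\subset S_G$ is \emph{dormant} if it is a slab, or if it is wide and $G_D$ is amenable.
\end{definition}

\begin{lemma}\label{lem:dormant}
If $D$ is dormant and $T\subset D$ is essential, then $D=T\cup T^\perp$. In particular, distinct dormant sets have spherical intersection.
\end{lemma}
\begin{proof}
A slab $T_0\cup T_0^\perp$ has $T_0$ as its only essential subset. Suppose that $D$ is wide. By (C3), $T$ is a union of affine components of $D$, so $D\subset T\cup T^\perp$. If $T$ is reducible or $T^\perp$ is non-spherical, then $T\cup T^\perp$ is a union of two commuting non-spherical sets. Otherwise $T$ is the only non-spherical component of $D$, so it is affine of rank at least $3$, and $T^\perp$ is spherical. In both cases the maximality of $D$ gives $D=T\cup T^\perp$.
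\end{proof}

\begin{proposition}\label{prop:cox}
If $E\in\Lambda_k(S_G)$ is not dormant, then $G_E$ is carried by $\cP_k$.
\end{proposition}
\begin{proof}
Let $k=0$. Then $G_E=G_{T_1}\times G_{T_2}$, with $G_{T_1}$ infinite and $G_{T_2}$ non-amenable. An infinite cyclic subgroup of $G_{T_1}$ is carried by $\cP_0$, by Lemma~\ref{lem:cox-base}. Two applications of Lemma~\ref{lem:cox-normalizer} show that $G_{T_2}$, and then $G_E$, are carried by $\cP_0$.

Assume the statement for $k$, and let $E\in\Lambda_{k+1}(S_G)$ be non-dormant. It is the union of an equivalence class $\cC\subset\Lambda_k(S_G)$. Let $D\in\cC$ be dormant. Since $D\ne E$, some other member $E'$ of $\cC$ has non-spherical intersection with $D$. By Lemma~\ref{lem:dormant}, $E'$ is not dormant, so $G_{E'}$ is carried by $\cP_k$. Choose an essential set $T\subset D\cap E'$. Then $G_T$ is infinite and carried by $\cP_k$, and $G_D$ normalizes it by Lemma~\ref{lem:dormant}. So $G_D$ is carried by $\cP_k$, by Lemma~\ref{lem:cox-normalizer}.

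Thus $G_D$ is carried by $\cP_k$ for every $D\in\cC$, dormant or not. These subgroups lie in one cluster of subgroups carried by $\cP_k$, and each of them stabilizes it. They generate $G_E$. By Proposition~\ref{prop:cluster} and Lemma~\ref{lem:cox-merge}, $G_E$ is carried by $\cP_{k+1}$.
\end{proof}

\section{Main theorems}\label{sec:main}
\emph{We apply Propositions~\ref{prop:fbc} and~\ref{prop:cox} to two-sided couplings. Von Neumann equivalent groups have such a coupling, so this proves Theorems~\ref{thm:A} and~\ref{thm:B}.}

\begin{theorem}[Theorem A]
If two non-amenable free-by-cyclic groups $G$ and $H$ have a two-sided coupling, then $\deg G=\deg H$.
\end{theorem}
\begin{proof}
By symmetry, it suffices to prove that $\deg H\le k$ when $k=\deg G$ is finite. By Proposition~\ref{prop:fbc}, $G$ is carried by $\cP_k(H)$. So $z(G,P_k(s))\ne0$ for some $s\in H$. By Lemma~\ref{lem:support}(5), $P_k(s)$ has finite index in $H$, and Remark~\ref{rem:degree} gives $\deg H\le k$.
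\end{proof}

\begin{theorem}[Theorem B]
Let $(G,S_G)$ and $(W,S)$ be Coxeter systems of finite rank, with $G$ and $W$ non-amenable. If $G$ and $W$ have a two-sided coupling, then the two systems have the same hypergraph index.
\end{theorem}
\begin{proof}
By symmetry, it suffices to assume that $(G,S_G)$ has finite index $k$ and to prove that the index of $(W,S)$ is at most $k$.

We first check that $S_G$ is not dormant. Since $G$ is non-amenable, we only need to exclude that $S_G$ is a slab $T\cup T^\perp$. In that case every non-spherical subset of $S_G$ contains $T$. As $k$ is finite, $S_G$ has a wide subset, and this forces $T$ to be irreducible affine. Then $G$ is amenable, a contradiction.

If all members of $\Lambda_0(S_G)$ were dormant, Lemma~\ref{lem:dormant} would give $\Lambda_k(S_G)=\Lambda_0(S_G)$, and $S_G$ would be dormant. So $S_G$ has a non-dormant wide subset. Hence $G$ has an infinite cyclic subgroup with non-amenable centralizer, and $S$ has a wide subset by Lemma~\ref{lem:cox-base}.

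By Proposition~\ref{prop:cox}, $G$ is carried by $\cP_k$. By Lemma~\ref{lem:support}(5), there is $E\in\Lambda_k(S)$ such that $W_E$ has finite index in $W$. By (C2), $E$ contains every non-spherical component of $S$. Each wide set and each slab contains every spherical component of $S$, so $E$ contains these as well. Therefore $E=S$, and the hypergraph index of $(W,S)$ is at most $k$.
\end{proof}

\end{document}
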